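\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\bone}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\title{Schmidt's counting theorem with a fixed shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

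\begin{document}
\maketitle

\begin{abstract}
  In 1960, Schmidt showed that almost every lattice has the expected
  number of points in any given increasing family of Borel sets, with
  an error of about square-root size. We prove this for almost every
  linear image of $\ZZ^n+\alpha$, where $n\geq 2$ and the shift
  $\alpha$ is fixed and arbitrary. For $n\geq 3$ the proof gives a
  variance bound of Rogers type that is uniform in $\alpha$.
  Consequently, for every shift, generic inhomogeneous quadratic forms
  satisfy the effective Oppenheim theorem with the optimal exponent
  $n-2$, together with a power-saving count. This settles a problem
  left open by Ghosh, Kelmer, and Yu. We also show, for $n\geq 3$, that
  almost every linear image of a Meyer set has infinitely many points
  in any given Borel set of infinite volume.
\end{abstract}

\tableofcontents

\section*{Notation and conventions}

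\begin{itemize}
\item $|\cdot|$ is the Euclidean norm, $\vol$ is Lebesgue measure,
  $e(x)=\exp(2\pi i x)$, and
  $\widehat f(\zeta)=\int f(u)e(-u\cdot\zeta)\,du$.
\item $G_n=\SL_n(\RR)$ for $n\geq 3$, and $G_2=\GL_2(\RR)$. Haar measure
  on $G_n$ is denoted by $m$, and ``almost every $g$'' refers to it.
\item The letters $R,R',Q$ range over $1,2,4,\dots$, and $x\sim R$ means
  $R\leq x<2R$.
\item When $g$ ranges over a compact set, $C\geq 2$ is a bound for
  $\|g\|$ and $\|g^{-1}\|$ on that set, and
  $\cA_R=\{u: R/C\leq |u|\leq 2CR\}$. Thus $|v|\sim R$ implies
  $gv\in\cA_R$. The annuli $\cA_R$ have bounded overlap.
\end{itemize}

\section{Introduction and results}

\subsection{Setting}

Fix a vector $\alpha\in\RR^n$, and consider the affine lattices
$g(\ZZ^n+\alpha)$ with $g\in G_n$. A Borel set $S\subseteq\RR^n$ of finite
volume is expected to contain about $\vol(S)/|\det g|$ of their
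points. The error in this prediction is
\[
  D_\alpha(g,S)=\#\bigl(g(\ZZ^n+\alpha)\cap S\bigr)-\frac{\vol(S)}{|\det g|}.
\]
Many inhomogeneous Diophantine problems amount to a choice of $S$. If
$S$ is a thin neighborhood of a quadric, one is counting values of an
inhomogeneous quadratic form. If $S$ is a union of small balls centered
on a line, one is counting inhomogeneous rational approximations to a
vector.

Our question is \emph{how large is $D_\alpha(g,S)$ for typical $g$?} The
set $S$ has no regularity, and there is no averaging over $\alpha$.

\subsection{Counting theorems}

The model is the case $\alpha=0$. Using the mean value formulas of
Siegel (1945,~\cite{Siegel}) and Rogers (1955,~\cite{Rogers}), Schmidt
(1960,~\cite{Schmidt60}) proved that along any increasing family of
Borel sets of volume $V\to\infty$, the error is at most $V^{1/2}$ times a
power of $\log V$ for almost every $g$. The power is $3/2+\eps$ when
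$n\geq 3$. The method also works for almost every pair $(g,\alpha)$, by
the second moment formula on the space of affine
lattices~\cite{Athreya,EMV}. R\"uhr, Smilansky, and Weiss~\cite{RSW}
extended it to cut-and-project sets that are typical for suitable
homogeneous measures.

Athreya and Margulis (2018,~\cite{AM}) and Kelmer and Yu
(2020,~\cite{KY}) applied Rogers' formula to effective versions of
Oppenheim's conjecture. The inhomogeneous problem concerns the system
\begin{equation}\label{eq:opp}
  |P(v+\alpha)-y|<t^{-\kappa},\qquad |v|\leq t,\qquad v\in\ZZ^n,
\end{equation}
where $P$ is a generic indefinite quadratic form in $n\geq 3$ variables
and $y\in\RR$ is fixed. For $\alpha=0$, their work shows
that~\eqref{eq:opp} is solvable for all large $t$ whenever $\kappa<n-2$,
as Ghosh, Gorodnik, and Nevo~\cite{GGN} had predicted.

Ghosh, Kelmer, and Yu (2022,~\cite{GKY}) took up the case of a fixed
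shift. For rational $\alpha$ they proved a second moment formula on a
congruence quotient of $\SL_n(\RR)$, and deduced the full range
$\kappa<n-2$ with an asymptotic count. For irrational $\alpha$ there is no
such quotient, since the stabilizer of $\ZZ^n+\alpha$ has infinite
covolume. By rational approximation they solved~\eqref{eq:opp} for
$n\geq 5$, under two Diophantine conditions on $\alpha$, and for $\kappa$
below an explicit bound that is always less than $1$. They left open
whether this loss comes from the method, or whether some irrational
shifts really behave worse than generic ones.

For balls centered at the integer points of a coordinate axis, the
question of infinitely many hits is the inhomogeneous Khintchine theorem
without monotonicity. In dimensions $n\geq 3$ that theorem is due to
Ennola (1967,~\cite{Ennola}), following
Gallagher~\cite{Gallagher}. Dimension two was settled only recently, by
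Allen, Hauke-Treuer, and Ram\'irez (2026,~\cite{AHR}).

\subsection{Main results}

Our first theorem says that there are no exceptional shifts. By an
\emph{increasing family} we mean Borel sets $(S_T)_{T\geq 1}$, increasing
with $T$, whose volumes $V_T$ are finite and tend to infinity.

\begin{theorem}\label{thm:schmidt}
  Fix $n\geq 2$, $\alpha\in\RR^n$, and an increasing family $(S_T)$ in
  $\RR^n$. For almost every $g\in G_n$ and every $\eps>0$, as
  $T\to\infty$,
  \[
    D_\alpha(g,S_T)=
    \begin{cases}
      O\bigl(V_T^{1/2}(\log V_T)^{3/2+\eps}\bigr)&\text{if } n\geq 3,\\
      O\bigl(V_T^{1/2+\eps}\bigr)&\text{if } n=2.
    \end{cases}
  \]
  In particular, if $S$ is a Borel set of infinite volume, then
  $g(\ZZ^n+\alpha)\cap S$ is infinite for almost every $g$.
\end{theorem}

It follows from the next theorem, which replaces Rogers' formula.

\begin{theorem}\label{thm:rogers}
  Let $U\subseteq G_n$ be compact. Let $\alpha\in\RR^n$, $V\geq 1$, and
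  let $S\subseteq\RR^n$ be a Borel set with $\vol(S)\leq V$.
  \begin{enumerate}[label=\alph*)]
  \item If $n\geq 3$, then
    \[
      \int_U D_\alpha(g,S)^2\,dm(g)\ll_{U} V.
    \]
  \item If $n=2$, then for all $\eps>0$ and $Y>0$,
    \[
      m\{g\in U:|D_\alpha(g,S)|>Y\}\ll_{U,\eps}\frac{V^{1+\eps}}{Y^2}+\frac1Y.
    \]
  \end{enumerate}
  The implied constants do not depend on $\alpha$ or $S$.
\end{theorem}

\begin{remark*}
  For $n\geq 3$ the error term is the same as Schmidt's. For $n=2$ we
  have $V^\eps$ in place of his power of $\log V$, and the determinant of
  $g$ must be allowed to vary. We make no claim for $\SL_2(\RR)$.
\end{remark*}

The proof of part (a) does not require periodicity. It applies to the
following sets as well.

\begin{definition}
  A uniformly discrete set $X\subseteq\RR^n$ is \emph{weakly Meyer} if
  $X-X\subseteq X+F$ for some finite set $F$. It is a \emph{Meyer set} if
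  it is also relatively dense. A \emph{regular model set} is a set
  \begin{equation}\label{eq:model}
    \{v:(v,y)\in\Gamma+\alpha,\ y\in W\},
  \end{equation}
  where $\Gamma\subseteq\RR^n\times\RR^k$ is a lattice that projects
  injectively to $\RR^n$ and densely to $\RR^k$, $\alpha\in\RR^{n+k}$, and
  $W\subseteq\RR^k$ is bounded, with nonempty interior and null boundary.
\end{definition}

\begin{theorem}\label{thm:meyer}
  Fix $n\geq 3$.
  \begin{enumerate}[label=\alph*)]
  \item Let $X\subseteq\RR^n$ be a Meyer set and $S$ a Borel set. For
    almost every $g$, the set $gX\cap S$ is finite or infinite according
    as $\vol(S)$ is finite or infinite.
  \item Let $X$ be the regular model set~\eqref{eq:model} and $(S_T)$ an
    increasing family. For almost every $g$,
    \[
      \lim_{T\to\infty}\frac{\#(gX\cap S_T)}{V_T}=\frac{\vol(W)}{\covol(\Gamma)}.
    \]
  \end{enumerate}
\end{theorem}

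\subsection{About the proofs}

\paragraph{Dimension at least three.}
Second moments in this subject are usually split into two parts.
Linearly independent vectors give independent events, and parallel
vectors are treated separately. This is how Rogers' formula is
organized, and also the overlap estimates for linear forms
in~\cite{Sprindzuk,Ramirez}. When $g$ ranges over a compact set, the
independence is only approximate. If $f$ oscillates at frequency $M$,
then $f(gv)$ and $f(gw)$ are nearly orthogonal unless $w$ is within about
$1/M$ of the line $\RR v$ (Lemma~\ref{lem:corr}).

At distance $R$ from the origin, such nearly parallel pairs are scarce
as soon as $M\geq R$, whatever the shift (Lemma~\ref{lem:tubes}). For
$M<R$ we apply Poisson summation. It exchanges position with frequency,
and it turns the shift into coefficients of modulus one, so the same
estimate applies on the dual lattice. The decomposition is analogous to
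an approximate functional equation.

\paragraph{Dimension two.}
Here the count of nearly parallel pairs loses a factor $\log R$, and $R$
is not bounded in terms of $V$. We sort correlated pairs by their short
relations $bv-aw=\eta$. The relations caused by good rational
approximations to $\alpha$ are controlled by discarding a sparse set of
points. This is a form of the shift reduction of
Schmidt~\cite{Schmidt64} and Chow--Technau~\cite{CT}; the idea of
combining it with a Bohr set estimate in dimension two appears
in~\cite{AHR}. Arbitrary Borel sets require a further estimate, showing
that few scales of $a$ matter. It comes from a high moment of a Dirichlet
polynomial (Lemma~\ref{lem:dilates}), in the spirit of work on GCD sums
such as~\cite{LR}.

\section{Applications}

In the first two applications, $n\geq 3$ and $P$ is a real homogeneous
polynomial on $\RR^n$ of degree $d<n$. We assume that $P$ takes both
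signs, and that $\nabla P\neq 0$ at every nonzero real zero of $P$. Every
nondegenerate indefinite quadratic form qualifies. In that case the
forms $P\circ g$ are all the forms with the signature and determinant of
$P$.

By Euler's identity, $0$ is a regular value of $P\circ g$ on the unit
sphere. The image of surface measure under $P\circ g$ therefore has a
density $p_g(x)$ near $x=0$, which is smooth in $(g,x)$ and satisfies
$p_g(0)>0$. Put $c_g=p_g(0)/(n-d)$. Polar coordinates give
\begin{equation}\label{eq:volume}
  \vol\{v:P(gv)\in I,\ |v|\leq t\}=c_g|I|t^{n-d}+O\bigl(1+|I|t^{n-d-1/2}\bigr),
\end{equation}
uniformly for $t\geq1$, for $g$ in a compact set, and for Borel subsets
$I$ of a fixed bounded interval. Indeed, each large radius $r$
contributes $r^{n-1}|I|r^{-d}(p_g(0)+O(r^{-d}))\,dr$.

\subsection{Theorem~\ref{thm:rogers} $\implies$ Ghosh--Kelmer--Yu 2022 for every shift}

For $d=2$ and rational $\alpha$, the following is the counting theorem
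of~\cite{GKY}.

\begin{theorem}\label{thm:opp}
  Fix $\alpha\in\RR^n$ and $0\leq\kappa<n-d$. Let $(I_t)_{t\geq 1}$ be a
  decreasing family of bounded Borel subsets of $\RR$ with measures
  $|I_t|=ct^{-\kappa}$, where $c>0$. There is $\gamma=\gamma(n,d,\kappa)>0$
  such that for almost every $g$,
  \[
    \#\{v\in\ZZ^n:P(g(v+\alpha))\in I_t,\ |v|\leq t\}
    =c_g|I_t|t^{n-d}+O(t^{n-d-\kappa-\gamma}).
  \]
  In particular, for every $\alpha$, $y$, and $\kappa<n-2$, and almost
  every indefinite quadratic form in $n\geq 3$ variables, the
  system~\eqref{eq:opp} is solvable for all large $t$.
\end{theorem}

\begin{proof}
  We discretize as in~\cite{KY}. Fix a compact set $U$. Put
  $s=n-d-\kappa$, $K=(n^2+4)/s$, and $t_j=j^K$. Note that $K>2$. Choose a
  set $U_j\subseteq U$ of $O(j^{n^2})$ points such that each $g\in U$ has
  some $g_0\in U_j$ with $\|g_0^{-1}g-\mathrm{Id}\|\leq 1/j$. For
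  $g_0\in U_j$, let
  \begin{align*}
    S^-&=\{u:P(u)\in I_{t_{j+1}},\ |g_0^{-1}u|\leq(1-2/j)t_j\},\\
    S^+&=\{u:P(u)\in I_{t_{j}},\ |g_0^{-1}u|\leq(1+2/j)t_{j+1}\}.
  \end{align*}
  If $j$ is large, $t_j\leq t\leq t_{j+1}$, and $g_0$ is associated to
  $g$, then the count in the theorem lies between the numbers of points
  of $g(\ZZ^n+\alpha)$ in $S^-$ and in $S^+$. By~\eqref{eq:volume}, both
  sets have volume $c_g|I_t|t^{n-d}(1+O(1/j))\asymp t_j^s$.

  By Theorem~\ref{thm:rogers}(a), the set of $g\in U$ for which
  $|D_\alpha(g,S^\pm)|>t_j^s/j$ for some sign and some $g_0\in U_j$ has
  measure $O(j^{n^2+2}t_j^{-s})=O(j^{-2})$. The Borel--Cantelli lemma
  gives the formula with $\gamma=1/K$. For the last assertion, take
  $I_t=(y-t^{-\kappa},y+t^{-\kappa})$.
\end{proof}

\subsection{Theorem~\ref{thm:meyer} $\implies$ a dichotomy for values of forms}

The next result shows, in particular, that $n-d$ is the critical exponent
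for every shift. For $X=\ZZ^n$, see Kleinbock and Skenderi~\cite{KS}.

\begin{theorem}
  Let $X$ be a Meyer set, for example $\ZZ^n+\alpha$. Let $y\in\RR$ and
  let $\psi:[0,\infty)\to(0,\infty)$ be nonincreasing. For almost every
  $g$, the inequality $|P(gv)-y|<\psi(|v|)$ has finitely or infinitely
  many solutions $v\in X$ according as $\int_1^\infty\psi(r)r^{n-d-1}\,dr$
  converges or diverges.
\end{theorem}

\begin{proof}
  Let $E_\lambda=\{u:|P(u)-y|<\psi(\lambda|u|)\}$ for $\lambda>0$. By the
  computation behind~\eqref{eq:volume}, $E_\lambda$ has finite volume
  exactly when the integral converges. If $\|g\|,\|g^{-1}\|\leq k$, then
  the solution set lies between $X\cap g^{-1}E_k$ and
  $X\cap g^{-1}E_{1/k}$. Apply Theorem~\ref{thm:meyer}(a) for each positive
  integer $k$.
\end{proof}

\subsection{Theorem~\ref{thm:schmidt} $\implies$ Ennola 1967 and Allen--Hauke-Treuer--Ram\'irez 2026}

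The divergence theorems of~\cite{Ennola,AHR} are the case $\lambda_j=j$ of
the following statement about real denominators.

\begin{theorem}\label{thm:khintchine}
  Fix $n\geq 2$ and $\alpha\in\RR^n$. Let $\lambda_j$ be real numbers with
  $\lambda_{j+1}-\lambda_j\geq 1$, and let $\psi_j\geq 0$ satisfy
  $\sum\psi_j^n=\infty$. For almost every $x\in\RR^n$, there are
  infinitely many $j$ with $\dist(\lambda_jx,\ZZ^n+\alpha)<\psi_j$.
\end{theorem}

\begin{proof}
  We may assume $\psi_j\leq 1/2$. Fix a unit vector $u_0$. For each
  positive integer $k$, the open balls $B(\lambda_ju_0,\psi_j/k)$ are
  disjoint and have infinite total volume. For almost every $g$ and
  every $k$, infinitely many of them meet $g(\ZZ^n+\alpha)$. Taking
  $k\geq\|g^{-1}\|$ gives the conclusion for $x=g^{-1}u_0$. This suffices,
  since $g\mapsto g^{-1}u_0$ is a submersion onto $\RR^n\setminus\{0\}$.
\end{proof}

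\section{Examples}

Two examples mark the limits of the results.

\begin{example}[Dimension one]
  Duffin and Schaeffer~\cite{DS} constructed $\psi\leq 1/2$ with
  $\sum\psi(q)=\infty$ such that, for almost every $x$, the inequality
  $|qx-p|<\psi(q)$ has finitely many solutions. By Cassels'
  lemma~\cite{Cassels}, the same holds for every constant multiple of
  $\psi$. The set $S=\bigcup_qB(q,\psi(q))$ has infinite length, and yet
  $g\ZZ\cap S$ is finite for almost every real $g$.
\end{example}

\begin{example}[Delone sets]
  Theorem~\ref{thm:meyer}(a) fails for sets that are only uniformly
  discrete and relatively dense. Let $\Theta_j$ be a maximal
  $2^{-j}$-separated subset of the unit sphere. The set
  \[
    X=\{r\theta: j\geq 0,\ \theta\in\Theta_j,\ r\in\ZZ,\ r\sim 2^j\}
  \]
  has both properties. Let $r_j=2^{-j/(n-1)}$ and
  $S_j=\{u:u_1\sim 2^j,\ |(u_2,\dots,u_n)|\leq r_j\}$. These sets are
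  disjoint and have equal volume.

  If $g$ lies in a compact set and $gX$ meets $S_j$, then $g\theta$ is
  within $O(2^{-j}r_j)$ of the first axis for some $\theta\in\Theta_i$
  with $i=j+O(1)$. There are $O(2^{j(n-1)})$ such $\theta$. By
  Lemma~\ref{lem:density} below, the event has measure
  $O(r_j^{n-1})=O(2^{-j})$. Hence $gX\cap\bigcup_jS_j$ is finite for almost
  every $g$.
\end{example}

\section{Analytic and geometric tools}

The first lemma describes the distribution of a single point.

\begin{lemma}\label{lem:density}
  Let $U\subseteq G_n$ be compact and $S$ a Borel set. For $v\neq 0$,
  \[
    m\{g\in U:gv\in S\}\ll_U|v|^{-n}\vol(S).
  \]
  If $X$ has $O(1)$ points in each unit ball, then
  $\int_U\#(gX\cap S)\,dm\ll 1+\vol(S)$.
\end{lemma}

\begin{proof}
  For a unit vector $v$, the map $g\mapsto gv$ is a submersion, so it
  sends $m|_U$ to a measure with bounded density. Enlarging $U$ to
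  $U\cdot\mathrm{SO}(n)$ makes the bound independent of $v$, and the
  first claim follows by scaling. For the second, the points with
  $|v|\sim R$ contribute $O(\vol(S\cap\cA_R))$, and those with $|v|<1$
  contribute $O(1)$.
\end{proof}

The next lemma is the approximate independence of nonparallel points.

\begin{lemma}\label{lem:corr}
  Let $n\geq 3$ and $d\mu=\phi\,dm$, where
  $0\leq\phi\in C_c^\infty(G_n)$. Let $f_1,f_2\in L^2(\RR^n)$, and suppose
  $\widehat f_2$ vanishes on $\{|\zeta|<M\}$. For nonzero $v,w$,
  \[
    \Bigl|\int f_1(gv)\overline{f_2(gw)}\,d\mu(g)\Bigr|
    \ll_\mu\frac{\|f_1\|_2\|f_2\|_2}{(|v||w|)^{n/2}\,(1+M\dist(w,\RR v))^{n}}.
  \]
\end{lemma}

\begin{proof}
  Write $\langle g,B\rangle=\operatorname{tr}(gB^T)$ and
  $J(B)=\int e(\langle g,B\rangle)\,d\mu(g)$. The normal line to the
  hypersurface $\SL_n(\RR)$ at $g$ is spanned by the invertible matrix
  $g^{-T}$. So if $B\neq 0$ is singular, the function
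  $g\mapsto\langle g,B\rangle$ has no critical points. The singular
  matrices of norm one form a compact set, and integration by parts
  gives
  \[
    |J(B)|\ll(1+\|B\|)^{-2n-1}\qquad(\det B=0).
  \]

  By Lemma~\ref{lem:density} and density, we may assume
  $\widehat f_1,\widehat f_2\in C_c^\infty$. The integral in the lemma is
  then
  \[
    \iint\widehat f_1(\zeta)\overline{\widehat f_2(\zeta')}\,J(B)\,d\zeta\,d\zeta',
    \qquad B=\zeta v^T-\zeta'w^T.
  \]
  The matrix $B$ has rank at most $2$, so it is singular. Applying it to
  unit vectors orthogonal to $v$ gives
  $\|B\|\geq|\zeta'|\dist(w,\RR v)\geq M\dist(w,\RR v)$. Applying it to
  $v/|v|$ gives
  \[
    \sup_{\zeta'}\int(1+\|B\|)^{-n-1}\,d\zeta\ll|v|^{-n},
  \]
  and likewise the integral in $\zeta'$ is $O(|w|^{-n})$. Schur's test
  and Plancherel's theorem finish the proof.
\end{proof}

We now count nearly parallel pairs. For $v\neq 0$, define the tube
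\[
  T(v)=\{tv+u:0\leq t\leq 1,\ u\perp v,\ |u|\leq 1/|v|\}.
\]

\begin{lemma}\label{lem:tubes}
  Let $n\geq 3$, let $\Lambda\subseteq\RR^n$ be weakly Meyer, and put
  $\tau(v)=\sup_y\#(\Lambda\cap(T(v)+y))$. Uniformly in $x\in\RR^n$ and
  $R$,
  \[
    \sum_{v\in\Lambda+x,\ |v|\sim R}\tau(v)\ll_\Lambda R^n.
  \]
\end{lemma}

\begin{proof}
  Let $r_0\leq 1$ be a power of two such that $\Lambda$ is
  $r_0$-separated. For powers of two $Z\geq r_0$, put
  \[
    s(Z)=Z^{-n}\sup_x\sum_{v\in\Lambda+x,\ |v|\sim Z}\tau(v)<\infty.
  \]
  Let $L\geq 16$ and $R\geq 4/r_0$. Suppose $|v|\sim R$ and
  $\tau(v)>L$. Among $\tau(v)$ points of $\Lambda$ in a translate of
  $T(v)$, there are two whose difference $z$ has component at most
  $4R/\tau(v)$ along $v$. The component of $z$ orthogonal to $v$ is at
  most $2/|v|\leq r_0/2\leq|z|/2$. Therefore
  \[
    r_0\leq|z|\leq\frac{8R}{\tau(v)},\qquad \dist(v,\RR z)\leq\frac2{|z|},
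  \]
  where the last inequality holds because $v$ and $z$ span a
  parallelogram of area at most $2$.

  For a given $z$, the vectors $v$ in question lie in $O(R/|z|)$
  translates of $T(z)$. So there are $O(\tau(z)R/|z|)$ of them in
  $\Lambda+x$, and each has $\tau(v)\leq 8R/|z|$. Also, $z$ lies in one of
  finitely many fixed translates of $\Lambda$. Summing over $z$, and
  adding the vectors with $\tau(v)\leq L$, gives
  \[
    s(R)\ll_\Lambda L+\sum_{r_0\leq Z\leq 8R/L}(Z/R)^{n-2}s(Z).
  \]
  Since $n\geq 3$, we can fix $L$ so large that
  $s(R)\leq O_\Lambda(1)+\frac12\max_{Z<R}s(Z)$. By induction, $s$ is
  bounded.
\end{proof}

The last tool is for dimension two. It says that the integer dilates of
a distant set of small area cannot overlap much.

\begin{lemma}\label{lem:dilates}
  Let $R\geq 4C$, let $A\geq1$ be an integer, and let
  $E\subseteq\cA_R\subseteq\RR^2$ be a Borel set of area at most $V$. Put
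  $F(x)=\sum_{a\sim A}a^{-2}\bone_E(x/a)$. Then
  \[
    \|F*\bone_{B(0,1)}\|_2\ll_C\vol(E)^{1/2}\bigl(V(A/R+A^{-1/2})\bigr)^{1/60}.
  \]
\end{lemma}

\begin{proof}
  Let $\nu$ be the uniform probability measure on $\{\log a:a\sim A\}$,
  and let $\widetilde\nu(t)=A^{-1}\sum_{a\sim A}a^{it}$. The
  Kusmin--Landau inequality gives $|\widetilde\nu(t)|\ll 1/|t|$ for
  $1\leq|t|\leq A$. Van der Corput's third derivative
  test~\cite[Theorem~5.11]{Titchmarsh} gives
  $|\widetilde\nu(t)|\ll\lambda^{1/6}+A^{-1/2}\lambda^{-1/6}$ with
  $\lambda=|t|/A^3$. This is $O(A^{-1/12})$ for $A\leq|t|\leq A^{5/2}$.

  By Esseen's concentration inequality~\cite{Esseen}, the mass that
  $\nu^{*30}$ gives to an interval of length $1/T$ is
  \begin{equation}\label{eq:conc}
    \ll\frac1T\int_{-T}^T|\widetilde\nu(t)|^{30}\,dt\ll\frac1T+A^{-5/2}
  \end{equation}
  for $0<T\leq A^{5/2}$. The final bound then holds for all $T>0$ by
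  monotonicity.

  Now use coordinates $x=\exp(r+i\theta)$ on the cylinder
  $\RR\times(\RR/2\pi\ZZ)$, with $\nu$ placed on the first factor. Let
  $\Phi$ be the indicator of $E$ in these coordinates, so that
  $\|\Phi\|_2^2=\|\Phi\|_1\ll\vol(E)/R^2$ and $F\leq A^{-1}\Phi*\nu$. Put
  $N=AR$, and let $k$ be the uniform probability density on
  $[-2C/N,2C/N]^2$. The function $F*\bone_{B(0,1)}$ is supported where
  $N/C-1\leq|x|\ll N$. In this region $dx\asymp N^2\,dr\,d\theta$, and the
  unit disc about a point lies in the corresponding translate of the
  support of $k$. Hence
  \[
    \|F*\bone_{B(0,1)}\|_{L^2(\RR^2)}\ll R\,\|\Phi*\nu*k\|_2.
  \]
  By Plancherel's theorem and the inequalities of H\"older and Young,
  \[
    \|\Phi*\nu*k\|_2\leq\|\Phi*k\|_2^{29/30}\|\Phi*\nu^{*30}*k\|_2^{1/30}
    \leq\|\Phi\|_2\bigl(\|\Phi\|_1\|\nu^{*30}*k\|_\infty\bigr)^{1/60}.
  \]
  Finally, \eqref{eq:conc} gives
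  $\|\nu^{*30}*k\|_\infty\ll N+N^2A^{-5/2}=R^2(A/R+A^{-1/2})$.
\end{proof}

\section{Properties of oscillating functions}\label{sec:osc}

In this section $n\geq 3$, the measure $\mu$ is as in
Lemma~\ref{lem:corr}, and $C$ refers to its support. We single out the
functions whose frequency at distance $R$ is at least of order $R$.

\begin{definition}
  A function $h\in L^2(\RR^n)$ is \emph{oscillating of size $E$} if for
  each $R$ there are $a_R,b_R\in L^2(\RR^n)$ with $h=a_R+b_R$ on $\cA_R$,
  such that
  \[
    \widehat a_R=0\text{ on }B\bigl(0,R/(8C)\bigr),\qquad
    \sum_R\|a_R\|_2^2\leq E^2,\qquad \|b_R\|_{L^2(\cA_R)}\leq ER^{-n}.
  \]
\end{definition}

Such functions obey a Bessel inequality with arbitrary bounded
coefficients.

\begin{lemma}\label{lem:bessel}
  Let $\Lambda$ be weakly Meyer, $x\in\RR^n$, and $|c_v|\leq 1$. If $h$ is
  oscillating of size $E$, then
  \[
    \Bigl\|\sum_{v\in\Lambda+x,\ |v|\geq 1}c_vh(gv)\Bigr\|_{L^2(\mu)}\ll_{\Lambda,\mu}E,
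  \]
  provided the series converges absolutely for almost every $g$.
\end{lemma}

\begin{proof}
  By Fatou's lemma, we may assume that only finitely many $c_v$ are
  nonzero. For $|v|\sim R$, write $h(gv)=a_R(gv)+b_R(gv)$. By
  Lemma~\ref{lem:density}, the terms $b_R(gv)$ contribute
  $\ll\sum_RR^n\cdot R^{-n/2}\cdot ER^{-n}\ll E$.

  By Lemma~\ref{lem:corr}, the squared norm of the remaining sum is
  \[
    \ll\sum_{R\leq R'}\frac{\|a_R\|_2\|a_{R'}\|_2}{(RR')^{n/2}}
    \sum_{|v|\sim R}\ \sum_{|w|\sim R'}\bigl(1+R'\dist(w,\RR v)\bigr)^{-n},
  \]
  where $v,w\in\Lambda+x$. For $j\geq 0$, the vectors $w$ with
  $|w|\sim R'$ and $\dist(w,\RR v)\leq 2^j/R'$ lie in
  $O(2^{j(n-1)}R'/R)$ translates of $T(v)$. So the sum over $w$ is
  $O(\tau(v)R'/R)$. By Lemma~\ref{lem:tubes}, the whole expression is
  \[
    \ll\sum_{R\leq R'}(R/R')^{n/2-1}\|a_R\|_2\|a_{R'}\|_2\ll E^2.\qedhere
  \]
\end{proof}

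The next lemma splits a function into an oscillating part and a part
whose Fourier transform is oscillating.

\begin{lemma}\label{lem:split}
  Let $f$ be the indicator of a bounded Borel subset of
  $\{|u|\geq 1\}$. Then $f=f^\sharp+f^\flat$, where $f^\flat$ is a Schwartz
  function, $\int f^\flat=\int f$, and $f^\sharp=O(1)$ on $B(0,C)$.
  Moreover, $f^\sharp$ and $\widehat{f^\flat}$ are both oscillating of size
  $O(\|f\|_2)$. The constants depend only on $n$ and $C$.
\end{lemma}

\begin{proof}
  Fix a smooth function $0\leq\beta\leq 1$ that equals $1$ on $B(0,1)$ and
  is supported in $B(0,2)$. Let $\rho_Q$ be the inverse Fourier transform
  of $\beta(\cdot/Q)$. Then $\|\rho_Q\|_1\ll1$ and
  \begin{equation}\label{eq:tail}
    \int_{|u|\geq r}|\rho_Q(u)|\,du\ll(Qr)^{-n}\qquad(r>0).
  \end{equation}
  Let $f_Q$ be the restriction of $f$ to $|u|\sim Q$, and define the
  finite sums
  \[
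    f^\flat=\sum_Qf_Q*\rho_Q,\qquad f^\sharp=\sum_Q(f_Q-f_Q*\rho_Q).
  \]
  Clearly $f^\flat$ is Schwartz and has the same integral as $f$. The
  bound on $B(0,C)$ follows from~\eqref{eq:tail} with $r=Q/2$, applied to
  the terms with $Q\geq 2C$. Also,
  \begin{equation}\label{eq:flat}
    \|f^\flat\|_2\ll\|f\|_2.
  \end{equation}
  Indeed, after truncating $\rho_Q$ to $|u|\leq Q/2$, the terms of
  $f^\flat$ have supports of bounded overlap. The truncation changes the
  $Q$th term by $O(Q^{-2n}\|f\|_2)$.

  To see that $f^\sharp$ is oscillating, let $a_R$ be the sum of its terms
  with $R/(4C)\leq Q\leq 4CR$. Then $\widehat a_R$ vanishes on
  $B(0,R/(4C))$, and $\sum_R\|a_R\|_2^2\ll\|f\|_2^2$. For any other $Q$,
  the support of $f_Q$ is at distance $\gg R$ from $\cA_R$.
  By~\eqref{eq:tail}, the sum $b_R$ of the other terms has norm
  $\ll\sum_Q(QR)^{-n}\|f\|_2\ll R^{-n}\|f\|_2$ on $\cA_R$.

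  Now let $h=\widehat{f^\flat}=\sum_Q\widehat f_Q\,\beta(\cdot/Q)$. Fix a
  smooth function $\chi$ that equals $1$ on $\cA_1$ and is supported in
  $\{1/(2C)<|\zeta|<4C\}$. Put $h_R=\chi(\cdot/R)h$, so that $h_R=h$ on
  $\cA_R$. Let $b_R$ be the orthogonal projection of $h_R$ onto the
  functions with Fourier support in $B(0,R/(8C))$, and let
  $a_R=h_R-b_R$. By~\eqref{eq:flat},
  \[
    \sum_R\|a_R\|_2^2\leq\sum_R\|h_R\|_2^2\ll\|f\|_2^2.
  \]
  The inverse Fourier transform of $h_R$ is
  $\sum_{Q>R/(4C)}f_Q*K_{Q,R}$, where $K_{Q,R}$ is the inverse transform of
  $\chi(\cdot/R)\beta(\cdot/Q)$. In this range of $Q$, the functions
  $\chi(\zeta)\beta(R\zeta/Q)$ form a bounded set of Schwartz
  functions. So $K_{Q,R}$ has $L^1$ norm $O((QR)^{-n})$ on
  $\{|u|\geq Q/2\}$. The support of $f_Q$ is at distance at least $Q/2$
  from $B(0,R/(8C))$. Hence
  $\|b_R\|_2\ll\sum_Q(QR)^{-n}\|f\|_2\ll R^{-n}\|f\|_2$.
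\end{proof}

\section{Reductions}\label{sec:reductions}

Here we reduce Theorem~\ref{thm:schmidt} to Theorem~\ref{thm:rogers}, by
Schmidt's argument~\cite{Schmidt60}.

Given an increasing family, there are Borel sets
$\emptyset=E_0\subseteq E_1\subseteq\cdots$ with $\vol(E_j)=j$ such that,
for $j\geq 1$,
\begin{equation}\label{eq:chain}
  S_T\subseteq E_j\ \text{ if }V_T\leq j,\qquad E_j\subseteq S_T\ \text{ if }V_T>j.
\end{equation}
To see this, let $E_j^-$ be the union of the $S_T$ with $V_T\leq j$, and
let $E_j^+$ be the intersection of the others. Both are Borel, and
$\vol(E_j^-)\leq j\leq\vol(E_j^+)$. Inductively, one of $E_{j-1}$ and
$E_j^-$ contains the other, and both lie in $E_j^+$. So we can choose
$E_j$ of volume $j$ between $E_{j-1}\cup E_j^-$ and $E_j^+$.

\begin{proof}[Proof of Theorem~\ref{thm:schmidt} from Theorem~\ref{thm:rogers}]
  Fix a compact set $U$ and $\eps>0$. A \emph{$k$-block} is a set
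  $E_{(i+1)2^l}\setminus E_{i2^l}$ with $i,l\geq0$ and
  $(i+1)2^l\leq 2^k$. Each $E_j$ with $j\leq 2^k$ is a disjoint union of
  at most $k+1$ such blocks, by the binary expansion of $j$.

  Let $n\geq 3$. The sum of $D_\alpha(g,E)^2$ over all $k$-blocks $E$ has
  integral $O(k2^k)$ on $U$. By the Borel--Cantelli lemma, for almost
  every $g\in U$ this sum is $O(k^{2+\eps}2^k)$. Cauchy--Schwarz gives
  $|D_\alpha(g,E_j)|\ll k^{3/2+\eps}2^{k/2}$ for all $j\leq 2^k$.

  Let $n=2$, and put $Y=2^{k(1/2+\eps)}$. The set of $g\in U$ for which
  some $k$-block $E$ with $l\geq k/2$ has $|D_\alpha(g,E)|>Y$ has measure
  \[
    \ll\sum_{k/2\leq l\leq k}2^{k-l}\bigl(2^{l(1+\eps)}Y^{-2}+Y^{-1}\bigr)\ll k2^{-k\eps}.
  \]
  So for almost every $g\in U$, we have $|D_\alpha(g,E_j)|\ll kY$ for all
  multiples $j\leq 2^k$ of $2^{\lceil k/2\rceil}$.

  In both cases, the theorem follows from~\eqref{eq:chain} and the
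  monotonicity of the counting function.
\end{proof}

\section{Proof of Theorem~\ref{thm:rogers}(a)}

The theorem is the case $k=0$, $\Gamma=\ZZ^n$, $\omega=1$ of the following
proposition.

\begin{proposition}\label{prop:weighted}
  Let $n\geq 3$, and let $\Gamma\subseteq\RR^n\times\RR^k$ be a lattice
  that projects densely to $\RR^k$. Let $\omega$ be a Schwartz function on
  $\RR^k$ with compactly supported Fourier transform, and let
  $U\subseteq G_n$ be compact. For $\alpha\in\RR^{n+k}$, $V\geq 1$, and
  Borel sets $S$ with $\vol(S)\leq V$,
  \[
    \int_U\Bigl|\sum_{(v,y)\in\Gamma+\alpha}\omega(y)\bone_S(gv)
    -\frac{\widehat\omega(0)\vol(S)}{\covol(\Gamma)}\Bigr|^2dm(g)\ll_{\Gamma,\omega,U}V.
  \]
\end{proposition}

\begin{proof}
  We begin with an observation valid for any lattice
  $\Gamma\subseteq\RR^n\times\RR^k$. The set
  \[
    \Lambda=\{v:(v,y)\in\Gamma,\ y\in[-1,1]^k\}
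  \]
  is uniformly discrete, because $\Gamma$ has finitely many points in
  each compact set. As $(v,y)$ ranges over the points of $\Gamma+\alpha$
  with $y$ in a given cube of side $1$, the vectors $v$ lie in a translate
  of $\Lambda$, and each occurs $O_\Gamma(1)$ times. Covering $[-2,2]^k$ by
  such cubes shows that $\Lambda$ is weakly Meyer.

  Choose $\mu$ as in \S\ref{sec:osc}, with $\phi\geq 1$ on $U$. By
  Lemma~\ref{lem:density}, the sum in the proposition converges absolutely
  almost everywhere. So by Fatou's lemma we may assume that $S$ is
  bounded. Removing the open unit ball from $S$ changes the expression
  inside the absolute value by $O(1)$. We may therefore apply
  Lemma~\ref{lem:split} to $f=\bone_S$, for which $\|f\|_2\leq V^{1/2}$.

  Consider first $\sum\omega(y)f^\sharp(gv)$. The terms with $|v|<1$
  contribute $O(1)$. For the others, tile $\RR^k$ by unit cubes and apply
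  Lemma~\ref{lem:bessel} to each cube. The suprema of $|\omega|$ over the
  cubes are summable, so the total has norm $O(V^{1/2})$ in $L^2(\mu)$.

  For $f^\flat$, Poisson summation over the dual lattice $\Gamma^*$ gives
  \[
    \sum_{(v,y)\in\Gamma+\alpha}\omega(y)f^\flat(gv)
    =\frac1{\covol(\Gamma)}\sum_{(p,q)\in\Gamma^*}e\bigl((p,q)\cdot\alpha\bigr)\,
    \widehat\omega(q)\,\widehat{f^\flat}(g^{-T}p).
  \]
  If $p=0$, then $q\cdot y\in\ZZ$ for a dense set of $y$, so $q=0$. This
  term is $\widehat\omega(0)\vol(S)/\covol(\Gamma)$.

  In the other nonzero terms, $q$ lies in finitely many unit cubes. The
  map $g\mapsto g^{-T}$ sends $\mu$ to a measure of the same kind, with
  the same constant $C$. There are finitely many terms with $0<|p|<1$,
  and each has norm $O(V^{1/2})$ by Lemma~\ref{lem:density}
  and~\eqref{eq:flat}. The terms with $|p|\geq 1$ have total norm
  $O(V^{1/2})$, by Lemma~\ref{lem:bessel} and the opening observation
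  applied to $\Gamma^*$. None of these bounds depends on $\alpha$.
\end{proof}

\section{Proof of Theorem~\ref{thm:rogers}(b)}

Let $\Lambda=\ZZ^2+\alpha$. Choose a probability density
$\phi\in C_c^\infty(\GL_2(\RR))$, with respect to Lebesgue measure on
matrices, that is positive on $U^{-1}$. Let $h$ be a random matrix with
density $\phi$, and put $g=h^{-1}$. The density of $g$ is bounded, and it
is bounded away from zero on $U$. The constant $C$ refers to its
support. Implied constants may depend on $\phi$ and $\eps$ only.

Let $0<\eps<1/10$ and $\Delta=V^\eps$. By Markov's inequality, and since
$\eps$ is arbitrary, it suffices to write
\begin{equation}\label{eq:goal}
  D_\alpha(g,S)=D_1+D_2,\qquad\EE D_1^2\ll V^{1+3\eps},\qquad\EE|D_2|\ll1.
\end{equation}
Removing $B(0,8C^2\Delta)$ from $S$ changes $D_\alpha(g,S)$ by
$O(\Delta^2)$, which can be absorbed in $D_1$. So we assume that $S$ avoids
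this ball. Then $gv\in S$ implies $|v|\geq 8C\Delta$. Put
$S_R=S\cap\cA_R$ and $V_R=\vol(S_R)$. We have $\sum_RV_R\ll V$, and by
Lemma~\ref{lem:density},
\begin{equation}\label{eq:single}
  \PP(gw\in S)\ll V_R/R^2\qquad(|w|\sim R).
\end{equation}

\paragraph{Discarding points.}
Call a reduced fraction $r/s$ \emph{good} for a real number $x$ if
$|x-r/s|\leq s^{-2}$. Distinct fractions with denominators less than
$2\sigma$ are $(2\sigma)^{-2}$-separated, so there are $O(1)$ good fractions
with $s\sim\sigma$. Call $\alpha'\in\QQ^2$ \emph{good} if each of its
coordinates is good for the corresponding coordinate of $\alpha$. There
are $O(\log^2(2T))$ good vectors whose least common denominator is at
most $T$.

We \emph{discard} $w\in\Lambda$ if there are an integer $b$ and a good
vector $\alpha'$, with least common denominator $s$, such that
\begin{equation}\label{eq:discard}
  V^2<|b|\leq 2|w|,\qquad s\leq 3|b|,\qquad\gcd(b,s)=1,\qquad s(w-\alpha+\alpha')\in b\ZZ^2.
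\end{equation}
For given $b$ and $\alpha'$, this determines the integer vector $w-\alpha$
modulo $b$. So the number of discarded points with $|w|\sim R$ is
\[
  \ll\sum_{V^2<b\leq 4R}(R/b)^2\log^2(6b)\ll R^2/V.
\]
Let $D_2$ be the number of discarded $w$ with $gw\in S$.
By~\eqref{eq:single}, $\EE D_2\ll1$.

Let $M$ be $|\det g|$ times the number of remaining $w$ with $gw\in S$,
and put $D_1=(M-\vol(S))/|\det g|$. It remains to prove that
$\EE(M-\vol(S))^2\ll V^{1+3\eps}$.

\paragraph{The main term.}
For $F\in C_c^\infty(\RR^2\setminus\{0\})$, Poisson summation gives
\[
  \EE\,|\det g|\sum_{v\in\Lambda}F(gv)=\int F K_1,\qquad
  K_1(u)=\sum_{p\in\ZZ^2}e(p\cdot\alpha)\,\widehat\phi(pu^T).
\]
In the same way, for test functions supported on linearly independent
pairs,
\begin{gather*}
  \EE\,|\det g|^2\sum_{v,w\in\Lambda}F(gv,gw)=\iint FK_2,\\
  K_2(u,u')=\sum_{p,p'\in\ZZ^2}e\bigl((p+p')\cdot\alpha\bigr)\,\widehat\phi(pu^T+p'u'^T).
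\end{gather*}
These are identities of Radon measures, so they also hold for indicators
of Borel subsets of the respective domains.

Let $\Omega$ be the set of pairs with $|bu-au'|>\Delta$ for all nonzero
$(a,b)\in\ZZ^2$. Such pairs are linearly independent, and the matrices
$pu^T+p'u'^T$ form a $\Delta$-separated lattice. Since $\widehat\phi(0)=1$
and $\widehat\phi$ decays rapidly, $K_2=1+O(V^{-2})$ on $\Omega$. Similarly,
$K_1=1+O(V^{-2})$ on $S$. Hence
\[
  \EE M=\vol(S)+O(1),\qquad\EE M^2\leq\vol(S)^2+O(1+Z).
\]
Here $Z$ is the sum of $\PP(gv\in S,\,gw\in S)$ over pairs of undiscarded
points with $8C\Delta\leq|v|\leq|w|$ such that $|bv-aw|\leq C\Delta$ for
some nonzero $(a,b)\in\ZZ^2$. Thus $\EE(M-\vol(S))^2\ll V+Z$, and the task
is to show
\begin{equation}\label{eq:Z}
  Z\ll V^{1+3\eps}.
\end{equation}

\paragraph{Sorting the pairs.}
We claim that each pair counted in $Z$ satisfies a relation
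\begin{equation}\label{eq:relation}
  bv-aw=\eta,\qquad\gcd(a,b)=1,\qquad 1\leq a\leq|v|,\qquad|\eta|\leq 2C\Delta.
\end{equation}
The given relation has $a\neq0$, since $|v|>C\Delta$, and we may take
$a>0$. If $a>|v|$, then $w=\theta v+w^\perp$ with $\theta\in\RR$ and
$|w^\perp|\leq C\Delta/|v|$. Dirichlet's theorem gives integers
$1\leq a'\leq|v|$ and $b'$ with $|a'\theta-b'|\leq1/|v|$. Then
$|b'v-a'w|\leq1+C\Delta$, and we use $(a',b')$ instead. Dividing by the
greatest common divisor gives~\eqref{eq:relation}.

Choose one such relation for each pair, and call $(a,b,\eta)$ its
\emph{class}. Let $|v|\sim R$, $|w|\sim R'$, and $a\sim A$, with $A$ a
power of two. Then $A\leq R\leq R'$ and $R\geq4C$. Since
$|\eta|\leq|w|/4$,
\[
  a\leq2|b|,\qquad|b|\leq2|w|,\qquad|b|\asymp B:=AR'/R.
\]
The pairs in a class have the form $(v_0+az,\,w_0+bz)$ with
$z\in\ZZ^2$. So for given $R$ and $R'$, a class contains $O((R/A)^2)$
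pairs. By~\eqref{eq:single}, they contribute to $Z$ an amount
\begin{equation}\label{eq:class}
  \ll(R/A)^2\,V_{R'}/R'^2=V_{R'}/B^2.
\end{equation}

Put $t=b-a$, so that $\eta\in t\alpha+\ZZ^2$. If $t\neq0$, put
$\alpha'=\alpha-\eta/t\in t^{-1}\ZZ^2$. Call the class \emph{resonant} if
$t=0$ or if $\alpha'$ is good.

\paragraph{Resonant classes.}
If $t=0$, then $a=b=1$. Otherwise, the least common denominator $s$ of
$\alpha'$ divides $t$, so $s\leq3|b|$ and $\gcd(b,s)=1$. Moreover,
\[
  b\cdot s(v-\alpha+\alpha')=a\cdot s(w-\alpha+\alpha'),
\]
where both $s(v-\alpha+\alpha')$ and $s(w-\alpha+\alpha')$ are integer
vectors. So $b$ divides the second. Since $w$ was not discarded,
\eqref{eq:discard} forces $|b|\leq V^2$.

For each $b$ there are $O(|b|\Delta^2)$ classes. For each class and each
$R'$, there are $O(1)$ values of $R$. By~\eqref{eq:class}, the resonant
classes contribute
\[
  \ll\Delta^2\sum_{1\leq b\leq V^2}\frac1b\sum_{R'}V_{R'}\ll\Delta^2V\log(2V)\ll V^{1+3\eps}.
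\]

\paragraph{Nonresonant classes: the first bound.}
A nonresonant class has $\eta\neq0$. Let $Z(R,R',A,\delta)$ be the
contribution of nonresonant classes with the given $R,R',A$ and with
$|\eta|\sim\delta$. Here $\delta\leq2C\Delta$ is an integer power of two,
possibly less than $1$.

We claim that there are $O(\Delta\delta AB)$ such classes. If
$\delta\geq1/4$, this is clear, as each $(a,b)$ allows $O(\delta^2)$ values
of $\eta$. If $\delta<1/4$, then $t$ determines $\eta$, and it suffices to
show that $O(\delta B)$ values of $t$ occur.

Suppose $|t|\sim T$, with $T$ a power of two. Some coordinate of $\alpha'$
is a reduced fraction $r/s$ with
\[
  s\mid t,\qquad s^{-2}<|\alpha_i-r/s|<2\delta/T.
\]
Let $s\sim\sigma$, with $\sigma\leq T$ a power of two. Then
$\sigma^2\delta/T>1/8$. By separation, the number of possible fractions is
$O(1+\sigma^2\delta/T)=O(\sigma^2\delta/T)$. Each allows $O(T/\sigma)$ values
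of $t$. Summing over $\sigma\leq T$ and then over $T\ll B$ proves the
claim.

Together with~\eqref{eq:class}, the claim gives
\begin{equation}\label{eq:first}
  Z(R,R',A,\delta)\ll\Delta\delta\,(R/R')\,V_{R'}.
\end{equation}
This is summable in every parameter except $A$.

\paragraph{Nonresonant classes: the second bound.}
Put $H=A/R+A^{-1/2}$. We show that
\begin{equation}\label{eq:second}
  Z(R,R',A,\delta)\ll V\delta^{-2}H^{1/60}(V_R+V_{R'}).
\end{equation}
In each class, $v$ lies in a coset of $a\ZZ^2$. So only $O(R/A)$ pairs of
the class have $\dist(v,\RR\eta)<A$. By the proof of~\eqref{eq:first},
all such pairs contribute $O(\Delta\delta(A/R)V_{R'})$. This is
within~\eqref{eq:second}, because $\delta\ll\Delta$ and $\Delta^4\leq V$.

Fix a class and consider its other pairs. The random pair $(gv,g\eta)$
has density $O(|\det(v,\eta)|^{-2})$. Fix a point $(u,y)$ with $y\neq0$.
Let $\theta y$ be the orthogonal projection of $u$ on $\RR y$, and let
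$\ell=|u-\theta y|$. Suppose the density belonging to $v$ is nonzero at
$(u,y)$. Then some $g$ with $\|g\|,\|g^{-1}\|\leq C$ sends $(v,\eta)$ to
$(u,y)$, so
\[
  \ell\asymp\dist(v,\RR\eta)\geq A,\qquad|v-\theta\eta|\leq C\ell.
\]
There are $O((\ell/A)^2)$ such $v$ in the class, and each has density
$O((\ell\delta)^{-2})$. So the densities sum to $O((A\delta)^{-2})$.

The point $gw$ equals $u'=(bu-y)/a$, and $|y|\leq2C^2\Delta$. Change
variables from $y$ to $u'$, which gives a factor $a^2$. Summing over the
$O(\Delta^2)$ values of $\eta$ for each $(a,b)$, we find that the pairs in
question contribute $O(\Delta^2\delta^{-2}I)$, where
\[
  I=\sum_{a\sim A}\ \sum_{|b|\asymp B}\vol\{(u,u')\in S_R\times S_{R'}:|bu-au'|\leq2C^2\Delta\}.
\]
We can write $I=\int F_0\cdot(F*\bone_{B(0,2C^2\Delta)})$, with
\[
  F_0(x)=\sum_{|b|\asymp B}b^{-2}\bone_{S_R}(x/b),\qquad
  F(x)=\sum_{a\sim A}a^{-2}\bone_{S_{R'}}(x/a).
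\]
The triangle inequality gives $\|F_0\|_2\ll V_R^{1/2}$. Cover
$B(0,2C^2\Delta)$ by $O(\Delta^2)$ unit discs. Cauchy--Schwarz and
Lemma~\ref{lem:dilates} then give
\[
  I\ll\Delta^2(V_RV_{R'})^{1/2}(VH)^{1/60}.
\]
Since $\Delta^4V^{1/60}\leq V$, this proves~\eqref{eq:second}.

\paragraph{Conclusion.}
Take the geometric mean of~\eqref{eq:first} and~\eqref{eq:second}, with
weights $1-\eps$ and $\eps$:
\[
  Z(R,R',A,\delta)\ll\Delta V^\eps\,\delta^{1-3\eps}\,H^{\eps/60}\,(R/R')^{1/2}(V_R+V_{R'}).
\]
All parameters are powers of two. The sum of $\delta^{1-3\eps}$ over
$\delta\leq2C\Delta$ is $O(\Delta)$. The sum of $H^{\eps/60}$ over
$1\leq A\leq R$ is $O(1)$. The sum of $(R/R')^{1/2}(V_R+V_{R'})$ over
$R\leq R'$ is $O(V)$. So the nonresonant classes contribute
$O(V^{1+3\eps})$. This proves~\eqref{eq:Z}, and with
it~\eqref{eq:goal}. \qed

\section{Proof of Theorem~\ref{thm:meyer}}

Call a real function on $\RR^k$ a \emph{weight} if it is Schwartz and has
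compactly supported Fourier transform. If $W$ is bounded and has null
boundary, then there are weights $\omega_-\leq\bone_W\leq\omega_+$ whose
integrals are arbitrarily close to $\vol(W)$.

To construct them, first fix a weight $0\leq\Psi\leq1$ that is close to
$1$ on $W$. For small $\eta>0$, choose a weight $K\geq0$ of integral $1$,
with mass at most $\eta$ outside $B(0,\eta)$. Let $W^+$ be the
$\eta$-neighborhood of $W$, and let $W^-$ consist of the points at
distance more than $\eta$ from the complement of $W$. Then take
\[
  \omega_+=(1-\eta)^{-1}\,\bone_{W^+}*K,\qquad\omega_-=(\bone_{W^-}*K-\eta)\Psi.
\]

\paragraph{Part (b).}
Let $E_j$ be as in \S\ref{sec:reductions}. By
Proposition~\ref{prop:weighted}, Chebyshev's inequality, and the
Borel--Cantelli lemma, almost every $g$ satisfies
\[
  j^{-2}\sum_{(v,y)\in\Gamma+\alpha}\omega_\pm(y)\bone_{E_{j^2}}(gv)\longrightarrow
  \frac{\widehat\omega_\pm(0)}{\covol(\Gamma)}.
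\]
Using a sequence of pairs $\omega_\pm$, we get
$j^{-2}\#(gX\cap E_{j^2})\to\vol(W)/\covol(\Gamma)$ almost everywhere. The
result follows from~\eqref{eq:chain}.

\paragraph{Part (a).}
If $\vol(S)<\infty$, apply Lemma~\ref{lem:density}. Assume then that
$\vol(S)=\infty$. For $V\geq1$, let $E\subseteq S$ be a Borel set of volume
$V$, and put $N(g)=\#(gX\cap E)$.

Meyer's theorem~\cite{Meyer} (see also~\cite{Konieczny}) says that $X$ is
contained in finitely many translates of a set~\eqref{eq:model}, with $W$
bounded and with $\Gamma$ projecting densely to $\RR^k$. We may enlarge
$W$ to a ball. Proposition~\ref{prop:weighted}, applied to $\omega_+$,
gives a constant $C_X$ such that
\begin{equation}\label{eq:upper}
  \int_{U'}N\,dm\leq C_X\,m(U')V+O_{U'}(V^{1/2})
\end{equation}
for every relatively compact Borel set $U'\subseteq G_n$.

For a lower bound, let $\mathcal B'\subseteq\mathcal B$ be concentric balls
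in $G_n$ of radii $\delta$ and $2\delta$. There is $r>0$ such that every
$x\in\RR^n$ is within $r$ of some $v\in X$. If $|x|$ is large, then
$x=hv$ for some $h\in G_n$ so close to the identity that
$\mathcal B'h\subseteq\mathcal B$. By invariance of $m$,
\[
  m\{g\in\mathcal B':gx\in E\}\leq m\{g\in\mathcal B:gv\in E\}.
\]
Integrating over these $x$ gives
\begin{equation}\label{eq:lower}
  m(\mathcal B')\bigl(V-O_{\mathcal B}(1)\bigr)\leq\vol(B(0,r))\int_{\mathcal B}N\,dm.
\end{equation}

Suppose that for some $L$, the set $\mathcal Z=\{g:\#(gX\cap S)\leq L\}$
has positive measure. Center the balls at a density point of
$\mathcal Z$. We have $N\leq L$ on $\mathcal Z$. Apply~\eqref{eq:upper}
with $U'=\mathcal B\setminus\mathcal Z$, compare with~\eqref{eq:lower}, and
let $V\to\infty$. This gives
\[
  m(\mathcal B')\leq C_X\vol(B(0,r))\,m(\mathcal B\setminus\mathcal Z),
\]
which is impossible for small $\delta$. Hence $gX\cap S$ is infinite for
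almost every $g$. \qed

\end{document}
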